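\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{exm}{Example}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\1{\mathbf 1}

\begin{document}

\title{Weak transport inequalities for Latin squares and applications to concentration and sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the uniform law on Latin squares of order $n$ satisfies Marton's weak transport inequalities, with an absolute constant and an additive term $O(n\log^3n)$. Hence every Lipschitz function of a random Latin square has fluctuations $O(n^{3/2}\log^{3/2}n)$, and beyond this scale it has gaussian tails with variance of the optimal order $n^2$. We also obtain a polynomial time sampler whose output can be coupled with a uniform Latin square so that the expected proportion of differing cells is $O(n^{-1/2}\log^{3/2}n)$. The results hold for the $d$-edge-colourings of any $d$-regular bipartite graph, and concentration holds in a weaker form for Steiner triple systems. The proof couples trajectories: two random squares are exposed at rates chosen so that their exposed parts coincide at all times.
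\end{abstract}

\section{Introduction}

Talagrand's convex distance inequality \cite{Tal} holds for independent variables and for uniform permutations. Marton \cite{Mar} and Dembo \cite{Dem} derived it, in the independent case, from weak transport inequalities. It has since been extended to mixing sequences \cite{Sam}, to groups of permutations \cite{Sam2} and to conditioned Bernoulli variables \cite{AP}. For matrices subject to two families of constraints, on the rows and on the columns, functional inequalities come from the switch chain \cite{TY,FQW}.

A Latin square is subject to three families of constraints, and much less is known. The permanent estimates used by McKay and Wanless \cite{MW} and by Kwan and Sudakov \cite{KS} compare its first rows with a random Latin rectangle. The method of Kwan \cite{Kwan} compares a random subset of its entries with the triangle removal process. These tools give large deviation bounds for particular statistics, such as the discrepancy or the number of $2\times2$ subsquares \cite{KS,KSS}. They apply when the statistic can be estimated in the simpler model. To our knowledge, the general question of concentration of measure has remained open: it was not known that every Lipschitz function of the $n^2$ cells has fluctuations $o(n^2)$. The usual route through a Markov chain is closed, since no polynomial bound is known for the mixing time of the chain of Jacobson and Matthews \cite{JM}.

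In this paper we answer this question. Let $P$ be the uniform law on Latin squares of order $n\ge2$, write $P[f]=\int f\,dP$, and let $\K$ be the relative entropy. We prove that any two laws $Q,Q'$ admit a coupling $\pi$ of $X\sim Q$ and $Y\sim Q'$ such that
\begin{equation}\label{eq:intro}
\pi\Big[\sum_{\text{cells }c}\pi(X_c\ne Y_c\mid X)^2\Big]\le C\big(\K(Q|P)+\K(Q'|P)+n\log^3n\big).
\end{equation}
Throughout, $C$ denotes an absolute constant that may change from line to line. If $|f(x)-f(y)|$ is at most the number of cells where $x$ and $y$ differ, it follows that
\begin{equation}\label{eq:intro2}
P(|f-P[f]|\ge t)\le 2\exp\Big(-\frac{t^2}{Cn^2}\Big),\qquad t\ge Cn^{3/2}\log^{3/2}n.
\end{equation}
The exponent has the optimal order in this range. We also deduce a convex distance inequality, and a polynomial time algorithm that samples from $P$ up to an expected error of $O(n^{3/2}\log^{3/2}n)$ cells. We do not settle the range $n\ll t\ll n^{3/2}\log^{3/2}n$ in \eqref{eq:intro2}, nor the problem of sampling in total variation.

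Our formulation in terms of weak transport follows Wintenberger \cite{Win}, whose scheme resembles our coupling. There, a dependent vector is read as a trajectory, a Markov coupling is built from the conditional laws, and each step is paid for by a conditional entropy. No contraction is required: a perturbation may grow, provided that its total effect on the weak transport cost is summable. In \cite{Win} this effect is measured by coupling the futures of two different pasts. We have no such coupling for the completions of two different partial Latin squares. In our coupling the pasts never differ. The entries of $X$ and $Y$ are exposed at random times, and each triple (row, column, symbol) is exposed in both squares with the same intensity, namely the harmonic mean of its two conditional probabilities. The perturbation then appears in the conditional entropies. Their deficit grows at most like $e^t$, while the unexposed proportion decays like $e^{-t}$. The two rates match exactly, which gives the gaussian exponent in \eqref{eq:intro2}.

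Several other ingredients are borrowed. Exposure at exponential times is a localization scheme in the sense of Chen and Eldan \cite{CE}. The bounds of Section \ref{sec:ex} follow the entropy method of Radhakrishnan \cite{Rad} and Linial and Luria \cite{LL1,LL2}. Their weighted form and the use of fractional matchings of maximal entropy go back to Cuckler and Kahn \cite{CK}. Lemma \ref{lem:const} is an entropic analogue of the comparison with triangle removal in \cite{Kwan}.

Section \ref{sec:pre} contains the preliminaries. Section \ref{sec:wti} proves the weak transport inequality for a general triple system under an entropy condition. This condition is checked in Section \ref{sec:ex}, and the applications are given in Section \ref{sec:app}.

\section{Weak transport costs, fractional designs and exposure processes}\label{sec:pre}

\subsection{Weak transport costs on designs}

We fix a set of $3M$ points and a family $\mathcal T$ of $3$-element subsets, called triples. We assume that every point lies in exactly $D\ge2$ triples, and that two distinct triples share at most one point. Thus $|\mathcal T|=DM$. A \emph{design} is a set of $M$ disjoint triples. The set $\Omega$ of designs is assumed non-empty, and $P$ is the uniform law on $\Omega$.

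For Latin squares the points are the pairs (row, column), (row, symbol) and (column, symbol). A triple consists of the three pairs of an entry. Then $M=n^2$, $D=n$, and $|x\setminus y|$ is the number of cells where $x$ and $y$ differ.

For laws $Q,Q'$ on $\Omega$, the weak transport cost is given by
\[
\tilde W(Q,Q')^2=\inf_\pi\ \pi\Big[\sum_{e\in X}\pi(e\notin Y\mid X)^2\Big],
\]
where $\pi$ ranges over the couplings of $X\sim Q$ and $Y\sim Q'$. This is Marton's cost; in \cite{Win} it corresponds to $p=2$ and the Hamming distance. Suppose that non-negative weights $\alpha_e(x)$ satisfy
\begin{equation}\label{eq:cert}
f(x)-f(y)\le\sum_{e\in x}\alpha_e(x)\1_{e\notin y},\qquad x,y\in\Omega.
\end{equation}
Then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dual}
Q[f]-Q'[f]\le Q\Big[\sum_{e\in X}\alpha_e(X)^2\Big]^{1/2}\,\tilde W(Q,Q').
\end{equation}
Let $H$ be the Shannon entropy. We define the \emph{deficit} of $Q$ by
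\[
\D(Q)=\big(M(\log D-2)-H(Q)\big)_+ .
\]
Since $\K(Q|P)=H(P)-H(Q)$, we have $\D(Q)\le\K(Q|P)+\D(P)$. We write $\Phi(a)=a\log a-a+1\ge0$.

\subsection{Fractional designs}

A \emph{partial design} $R$ is a subset of a design. We put $m=M-|R|$, and we call a triple \emph{available} if it is disjoint from all triples of $R$. A \emph{fractional completion} of $R$ is a non-negative vector $q$, indexed by the available triples, such that $\sum_{e\ni v}q_e=1$ for every point $v$ not covered by $R$. In particular $\sum_eq_e=m$. The marginals of any law supported on $\{x\supset R\}$ form a fractional completion. Set
\[
S(R)=\max_q\sum_eq_e\log\frac1{q_e},\qquad F(R)=S(R)-2m,
\]
and let $p=p(R)$ be the maximizer. By concavity $p(\emptyset)\equiv1/D$, so $F(\emptyset)=M(\log D-2)$.

\begin{lemma}\label{lem:frac}
Every fractional completion $q$ of $R$ is supported in the support of $p$, and
\begin{equation}\label{eq:pyth}
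S(R)-\sum_eq_e\log\frac1{q_e}=\sum_{e:\,p_e>0}p_e\Phi(q_e/p_e).
\end{equation}
If $e\notin R$ and $R\cup\{e\}$ is a partial design, then
\begin{equation}\label{eq:rec}
F(R\cup\{e\})\le F(R)+\log p_e+2p_e.
\end{equation}
\end{lemma}

\begin{proof}
The function $u\log(1/u)$ has infinite slope at $0$, which gives the claim on supports. Hence $p+t(q-p)$ is a fractional completion for all small $|t|$. Differentiating at $t=0$ yields
\begin{equation}\label{eq:opt}
\sum_eq_e\log(1/p_e)=S(R),
\end{equation}
and \eqref{eq:pyth} follows.

Let $q$ be a fractional completion of $R\cup\{e\}$. Giving weight $1$ to $e$ turns it into a fractional completion of $R$. By \eqref{eq:opt} and $\log u\le u-1$,
\[
\sum_gq_g\log\frac1{q_g}=S(R)+\log p_e+\sum_gq_g\log\frac{p_g}{q_g}
\le S(R)+\log p_e+\sum_{g\cap e=\emptyset}p_g-(m-1).
\]
No other triple contains two points of $e$, so the triples meeting $e$ have total $p$-weight $3-2p_e$. The right hand side thus equals $S(R)+\log p_e-2+2p_e$.
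\end{proof}

\subsection{Exposure processes}

Let $X\sim Q$, and let $(\eta_e)_{e\in\mathcal T}$ be independent standard exponential clocks, independent of $X$. Consider rates $r_e(t)\in[0,2]$ that are functions of the history before time $t$, and put $\Lambda_e(t)=\int_0^tr_e$. A triple $e\in X$ is \emph{exposed} when $\Lambda_e$ reaches $\eta_e$. The history lists the exposed triples $e_i$ with their times $t_i$. We denote by $\F_t$ its $\sigma$-field, by $R_t$ the set of exposed triples, and by $Q_t$ the law of $X$ given $\F_t$. We set
\[
q_e(t)=\Pr(e\in X\setminus R_t\mid\F_t),\qquad\lambda_e(t)=r_e(t)q_e(t).
\]
Given $X$ and $\F_t$, the variables $\eta_e-\Lambda_e(t)$, $e\in X\setminus R_t$, are independent standard exponentials.

\begin{lemma}\label{lem:filter}
We have
\begin{equation}\label{eq:post}
Q_t(x)\ \propto\ Q(x)\,\1_{R_t\subset x}\exp\Big(-\sum_{e\in x\setminus R_t}\Lambda_e(t)\Big).
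\end{equation}
The history up to time $t$ has density $\prod_i\lambda_{e_i}(t_i-)\exp(-\int_0^t\sum_e\lambda_e)$, so that $e$ is exposed with intensity $\lambda_e$. Moreover, for almost every $t$,
\begin{equation}\label{eq:dH}
\frac d{dt}\E H(Q_t)=-\E\sum_e\lambda_e\log\frac1{q_e}.
\end{equation}
\end{lemma}

\begin{proof}
Given $X=x$, the density of the history is
\[
\1_{R_t\subset x}\prod_ir_{e_i}(t_i)e^{-\Lambda_{e_i}(t_i)}\prod_{e\in x\setminus R_t}e^{-\Lambda_e(t)}.
\]
Bayes' formula gives \eqref{eq:post}. The $Q$-average of this expression has logarithmic derivative $-\sum_e\lambda_e$ between exposures, and it is multiplied by $r_eq_e$ when $e$ is exposed. This gives the density.

Finally $\E H(Q_t)=-\E\log Q_t(X)$. When $e$ is exposed, $\log Q_t(X)$ increases by $\log(1/q_e)$. Between exposures its derivative is $\sum_er_eq_e-\sum_{e\in X\setminus R_t}r_e$, which has conditional mean zero.
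\end{proof}

\section{Weak transport inequalities}\label{sec:wti}

\subsection{The entropy condition and the main result}

\begin{dfn}
Let $\beta\ge1$ and $\varepsilon(u)=\min\{2,\beta(u+1/D)\}$. The triple system satisfies condition $(E_\beta)$ if, for every partial design $R$ and every law $Q$ supported on $\{x\supset R\}$,
\begin{equation}\label{eq:E}
H(Q)\le\sum_eq_e\Big(\log\frac1{q_e}-2+\varepsilon(q_e)\Big),\qquad q_e=Q(e\in X\setminus R).
\end{equation}
\end{dfn}

\begin{thm}\label{th:main}
There is an absolute constant $C_0$ such that, under $(E_\beta)$, all laws $Q,Q'$ on $\Omega$ satisfy
\[
\tilde W(Q,Q')^2\le C_0\Big(\D(Q)+\D(Q')+\frac{\beta M\log D}{D}\Big).
\]
\end{thm}

\begin{rmk}
Condition $(E_\beta)$ is only an upper bound on entropies. We need no lower bound on the number of completions of a partial design, and no local move between designs.
\end{rmk}

The rest of this section proves the theorem. We denote by $B$ the quantity in parentheses in its statement, and we put $\rho_s=e^{2s}/D$.

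\subsection{Exposure at constant rate}

We first take $r_e\equiv1$. Let $\F^0_s$, $R^0_s$, $Q_s^0$ and $q^0_e(s)$ be the corresponding objects. Thus $\F^0_s$ is generated by the pairs $(e,\eta_e)$ with $e\in X$ and $\eta_e\le s$. The next lemma shows that the marginals stay close to $\rho_s$. Put
\[
\kappa(s)=\E\sum_{e\text{ available}}\rho_s\Phi\big(q^0_e(s)/\rho_s\big).
\]

\begin{lemma}\label{lem:const}
Under $(E_\beta)$, for every $s_0\ge0$,
\[
\int_0^{s_0}e^{-s}\kappa(s)\,ds\le\D(Q)+24\beta(s_0+1)M/D.
\]
\end{lemma}

\begin{proof}
Write $\theta=e^{-s}$. A triple of $X$ is available with probability $\theta$. Any other triple meets three distinct triples of $X$, so it is available with probability $\theta^3$. The expected number of available triples is therefore $\theta M+\theta^3(D-1)M$. Also $\E\sum_eq^0_e=\theta M$. Expanding $\Phi$, we find
\begin{equation}\label{eq:expand}
\E\sum_eq_e^0\log\frac1{q_e^0}=\theta M\log(D\theta^2)+w(s)-\kappa(s),
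\qquad w(s)=(1-\theta^2)\frac{Me^s}D .
\end{equation}
Let $\Psi^0(s)=\theta M(\log(D\theta^2)-2)-\E H(Q^0_s)$. The first term has derivative $-\theta M\log(D\theta^2)$. By \eqref{eq:dH} and \eqref{eq:expand}, $(\Psi^0)'=w-\kappa$.

If $u>e^3\rho_s$, then $\rho_s\Phi(u/\rho_s)\ge2u\ge u\varepsilon(u)$. Otherwise $\varepsilon(u)\le22\beta\rho_s$. Hence
\[
\E\sum_eq^0_e\varepsilon(q^0_e)\le\kappa(s)+22\beta Me^s/D.
\]
With \eqref{eq:E} and \eqref{eq:expand}, this gives $\Psi^0(s)\ge-23\beta Me^s/D$. It follows that
\[
(e^{-s}\Psi^0)'=e^{-s}(w-\kappa-\Psi^0)\le24\beta M/D-e^{-s}\kappa .
\]
We integrate, using $\Psi^0(0)\le\D(Q)$ and the lower bound on $\Psi^0(s_0)$.
\end{proof}

\subsection{Coupling trajectories}

Fix $L=11$ and $T=\frac12\log D$. Along a history we define two families of rates $r_e$ and $r'_e$, with integrals $\Lambda_e$ and $\Lambda'_e$. Let $Q_t$ be given by \eqref{eq:post}, and let $Q'_t$ be given by the same formula with $Q'$ and $\Lambda'$. Denote their marginals by $q_e$ and $q'_e$, with the value $0$ on triples that are not available. With the convention $0/0=0$, put
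\[
\bar q_e=\frac{q_e+q'_e}2,\qquad\xi_e=\frac{q_e-q'_e}{q_e+q'_e},\qquad
\tau_e=\inf\Big\{t:\int_0^t|\xi_e|=L\Big\}.
\]
The triple $e$ is \emph{active} at time $t$ if $t<\tau_e$. The rates are
\begin{equation}\label{eq:rates}
r_e=(1-\xi_e)\1_{t<\tau_e},\qquad r'_e=(1+\xi_e)\1_{t<\tau_e}.
\end{equation}
Between exposures the supports of $Q_t$ and $Q_t'$ are fixed, so $\xi_e$ is a smooth bounded function of $(\Lambda,\Lambda')$. Thus \eqref{eq:rates} is a well posed differential equation between consecutive exposures and times $\tau_e$. We record that
\begin{equation}\label{eq:lag}
\Lambda_e(t)\le t+L\quad\text{for all }t,\qquad\Lambda_e(t)\ge t-L\quad\text{for }t\le\tau_e,
\end{equation}
and that the same holds for $\Lambda'_e$.

The rates are chosen so that
\[
r_eq_e=r'_eq'_e=\bar q_e(1-\xi_e^2)\1_{t<\tau_e}=:\lambda_e .
\]
In particular a triple can be exposed only if $q_e$ and $q_e'$ are both positive, so $Q_t$ and $Q'_t$ remain well defined. By Lemma \ref{lem:filter}, exposing $X\sim Q$ at the rates $r$ and exposing $Y\sim Q'$ at the rates $r'$ produce histories with the same law. We glue the two constructions along this common history. That is, given $\F_T$, we draw $X\sim Q_T$ and $Y\sim Q'_T$ independently. This defines a coupling $\pi$ of $Q$ and $Q'$ under which $R_T\subset X\cap Y$.

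We have $\xi_e=0$ once $e$ is exposed, and $r_e=0$ after $\tau_e$. So, almost surely, a triple $e\in X$ with $\tau_e\le T$ is never exposed. Define
\begin{align*}
I(t)&=\E\sum_{e:\,\tau_e\le t}q_e(t)=\E\#\{e\in X:\tau_e\le t\},&
N&=\E\sum_{e\in X}e^{-\tau_e}\1_{\tau_e\le T},\\
J(t)&=\E\sum_{e\text{ active}}\bar q_e\xi_e^4,&
U(t)&=\E\sum_eq_e\varepsilon(q_e).
\end{align*}
The quantities $I'$, $N'$, $U'$ and $\kappa'$ are the analogues for $Y$; in the rest of this section a prime always refers to $Y$. Note that
\begin{equation}\label{eq:IN}
\int_0^Te^{-t}I(t)\,dt+e^{-T}I(T)=N.
\end{equation}
An unexposed active triple $e\in X$ has $\eta_e>t-L$ by \eqref{eq:lag}. Therefore
\begin{equation}\label{eq:active}
\E\sum_{e\text{ active}}q_e(t)\le e^{L-t}M.
\end{equation}

\begin{lemma}\label{lem:cost}
We have
\[
\tilde W(Q,Q')^2\le C\Big(\frac MD+N\Big),\qquad
N+N'\le\frac{54}{L^4}\int_0^Te^{-t}J(t)\,dt.
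\]
\end{lemma}

\begin{proof}
Condition on $X$, fix $e\in X$ and let $v_e=\Pr(\tau_e\le T\mid X)$. If $e\notin Y$, then $e\notin R_T$, so either $\tau_e\le T$ or $\eta_e>T-L$. Hence $\pi(e\notin Y\mid X)\le v_e+e^{L-T}$.

By \eqref{eq:lag}, the event $t\le\tau_e\le T$ forces $\eta_e\ge t-L$, so its probability is at most $e^{L-t}$. If $v_e>0$, choose $t$ with $e^{L-t}=v_e/2$. We obtain
\[
\E[e^{-\tau_e}\1_{\tau_e\le T}\mid X]\ge e^{-t}v_e/2=e^{-L}v_e^2/4.
\]
Summing over $e\in X$ and using $e^{-2T}=1/D$ proves the first bound.

If $\tau_e\le T$, H\"older's inequality gives
\[
L^4\le\Big(\int_0^{\tau_e}e^{t/3}dt\Big)^3\int_0^{\tau_e}e^{-t}\xi_e^4\,dt
\le27e^{\tau_e}\int_0^{\tau_e}e^{-t}\xi_e^4\,dt.
\]
Thus $N\le27L^{-4}\int_0^Te^{-t}\,\E\sum_{e\text{ active}}q_e\xi_e^4\,dt$. We add the same bound for $N'$.
\end{proof}

Next we show that the adaptive rates create few large marginals, by comparison with the exposure at constant rate.

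\begin{lemma}\label{lem:U}
We have $U(t)\le C\beta Me^t/D+C\kappa(t+L)+2I(t)$, and likewise for $U'$.
\end{lemma}

\begin{proof}
Let $K=2e^{4L+2}$. Let $A$ be the set of triples that are active at time $t$ and satisfy $q_e(t)>K\rho_t$, and put $Z=\E\sum_{e\in A}q_e(t)$. We split the triples into the inactive ones, those of $A$, and the others. Using \eqref{eq:active} for the last group,
\[
U(t)\le2I(t)+2Z+\beta(K+1)\rho_te^{L-t}M.
\]
It remains to bound $Z$.

Run the constant rate exposure with the same $X$ and the same clocks. By the first inequality in \eqref{eq:lag}, a triple with $\eta_e>t+L$ plays no part in the history up to time $t$. So this history, and hence $A$, is $\F^0_{t+L}$-measurable. By the second inequality in \eqref{eq:lag}, given $X$ and $\F_t$, each $e\in X\cap A$ satisfies $\eta_e>t+L$ with probability at least $e^{-2L}$. Therefore
\[
Z=\E|X\cap A|\le e^{2L}\,\E\#\{e\in X\cap A:\eta_e>t+L\}=e^{2L}\,\E\sum_{e\in A}q^0_e(t+L).
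\]
For $u\ge0$ and $\rho>0$ we have $u\le e^2\rho+\rho\Phi(u/\rho)$. Moreover $\E|A|\le Z/(K\rho_t)$ and $\rho_{t+L}=e^{2L}\rho_t$. This gives
\[
Z\le e^{2L}\big(e^2\rho_{t+L}\E|A|+\kappa(t+L)\big)\le Z/2+e^{2L}\kappa(t+L),
\]
so $Z\le2e^{2L}\kappa(t+L)$.
\end{proof}

\subsection{The entropy balance}

The following inequality explains the choice of the harmonic mean. The coefficient $1$ in front of $\Phi(a)+\Phi(b)$ is essential.

\begin{lemma}\label{lem:point}
Let $a,b\ge0$ and $0<p\le1$. Put $c=(a+b)/2$, $\xi=(a-b)/(a+b)$ and $\ell=c(1-\xi^2)$. With the convention $\ell\log(ab)=0$ when $ab=0$,
\[
2(c-1)-\ell\log(ab)+4\ell p\le\Phi(a)+\Phi(b)-\frac{c\,\xi^4}6+16c^2p.
\]
\end{lemma}

\begin{proof}
We may assume that $c>0$. For $0\le w\le1$ let $h(w)=\Phi(1-w)=\sum_{k\ge2}w^k/(k(k-1))$. Since $a=c(1+\xi)$ and $b=c(1-\xi)$,
\begin{align*}
\Phi(a)+\Phi(b)&=2\Phi(c)+c\sum_{k\ge1}\frac{\xi^{2k}}{k(2k-1)}\ \ge\ 2\Phi(c)+c\Big(\xi^2+\frac{\xi^4}6\Big),\\
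2(c-1)-\ell\log(ab)&=-2\Phi(c)+2c\,\xi^2\log c+c\big(\xi^2-h(\xi^2)\big).
\end{align*}
It is therefore enough to prove that
\begin{equation}\label{eq:red}
2c\,\xi^2\log c+4\ell p\le4\Phi(c)+c\,h(\xi^2)+16c^2p.
\end{equation}
If $c<1/4$, the first term is non-positive and $\ell p\le1/4\le\Phi(c)$. If $c\ge1/4$, then $4\ell p\le16c^2p$. In that case put $y=\log c$ and $w=\xi^2/2$. Maximizing over $y$ gives
\[
2c\,\xi^2\log c-4\Phi(c)=4c\big(wy-(y-1+e^{-y})\big)\le4c\,h(w).
\]
Finally $4h(\xi^2/2)\le h(\xi^2)$, term by term in the series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Consider the joint deficit
\[
\Psi(t)=\E\big[2F(R_t)-H(Q_t)-H(Q'_t)\big],\qquad\Psi(0)\le\D(Q)+\D(Q').
\]
Let $p=p(R_t)$, and put $a_e=q_e/p_e$, $b_e=q'_e/p_e$ and $c_e=\bar q_e/p_e$. The sums below run over the support of $p$, which contains those of $q$ and $q'$. By \eqref{eq:pyth} and \eqref{eq:E},
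\begin{equation}\label{eq:low}
0\le\E\sum_ep_e\big(\Phi(a_e)+\Phi(b_e)\big)\le\Psi(t)+U(t)+U'(t).
\end{equation}
The function $\Psi$ is absolutely continuous. By \eqref{eq:rec} and \eqref{eq:dH},
\[
\frac{d\Psi}{dt}\le\E\sum_e\lambda_e\big(4p_e-\log(a_eb_e)\big).
\]
We add $\sum_e2p_e(c_e-1)$ to the right hand side. This sum vanishes because $p$, $q$ and $q'$ have the same mass. For an active triple we apply Lemma \ref{lem:point} and multiply by $p_e$. For an inactive triple, $\lambda_e=0$ and $2p_e(c_e-1)\le q_e+q'_e$. We obtain
\[
\frac{d\Psi}{dt}\le\E\sum_ep_e\big(\Phi(a_e)+\Phi(b_e)\big)-\frac J6+16\,\E\sum_e\bar q_e^{\,2}+I+I'.
\]
Since $u\le\varepsilon(u)$ on $[0,1]$, the third term is at most $8(U+U')$. By \eqref{eq:low} and Lemma \ref{lem:U},
\begin{align*}
\frac{d\Psi}{dt}&\le\Psi-\frac J6+9(U+U')+I+I'\\
&\le\Psi-\frac J6+19(I+I')+C\Big(\frac{\beta Me^t}D+\kappa(t+L)+\kappa'(t+L)\Big).
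\end{align*}
We multiply by $e^{-t}$ and integrate over $[0,T]$. By Lemma \ref{lem:const} with $s_0=T+L$, the last term contributes at most $CB$. Hence
\[
e^{-T}\Psi(T)+\frac16\int_0^Te^{-t}J\,dt\le CB+19\int_0^Te^{-t}(I+I')\,dt.
\]
At the final time, \eqref{eq:low}, \eqref{eq:active} and $\varepsilon\le2$ give
\[
e^{-T}\Psi(T)\ge-4e^LM/D-2e^{-T}\big(I(T)+I'(T)\big).
\]
Together with \eqref{eq:IN} and Lemma \ref{lem:cost}, this yields
\[
\frac16\int_0^Te^{-t}J\,dt\le CB+19(N+N')\le CB+\frac{19\cdot54}{L^4}\int_0^Te^{-t}J\,dt.
\]
As $19\cdot54/11^4<1/12$, the integral is at most $CB$. Lemma \ref{lem:cost} then gives $N\le CB$, and finally $\tilde W(Q,Q')^2\le CB$.
\end{proof}

\section{Examples of systems satisfying $(E_\beta)$}\label{sec:ex}

Both proofs below reveal $X\setminus R$ in a random order independent of $X$, and use the chain rule. Suppose that the next step reveals the triple $X_v$ covering a point $v$. Let $Z_v\le1$ be the total $q$-weight of the triples containing $v$ that are disjoint from those already revealed. Comparing the conditional law of $X_v$ with the law $q_e/Z_v$ shows that the entropy of this step is at most the conditional expectation of $\log(Z_v/q_{X_v})$.

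\subsection{General triple systems}

\begin{prop}\label{pr:gen}
Every triple system as in Section \ref{sec:pre} satisfies $(E_\beta)$ with $\beta=2\sqrt D$.
\end{prop}

\begin{proof}
Give independent uniform labels in $[0,1]$ to the points not covered by $R$. Scan these points by decreasing label, and reveal $X_v$ whenever $v$ is still uncovered.

Condition on $X$ and on the label $t$ of $v$, and write $e=X_v$. A step takes place at $v$ with probability $t^2$; condition on this event too. Let $g\ne e$ contain $v$, with $q_g>0$. Its two other points lie in two distinct triples of $X\setminus(R\cup\{e\})$. It counts in $Z_v$ only if the six labels of these triples are below $t$. By Jensen's inequality, the conditional mean of $\log Z_v$ is at most $\log(q_e+(1-q_e)t^6)$. Summing over the three points of each triple and putting $u=t^3$, we get
\[
H(Q)\le\sum_eq_e\Big(\log\frac1{q_e}+\int_0^1\log\big(q_e+(1-q_e)u^2\big)\,du\Big).
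\]
The integral is non-positive. It is also at most
\[
-2+\int_0^\infty\log(1+q_e/u^2)\,du=-2+\pi\sqrt{q_e}\le-2+2\sqrt D\,(q_e+1/D).\qedhere
\]
\end{proof}

\begin{exm}[Steiner triple systems]\label{ex:sts}
Let $n\equiv1$ or $3\pmod6$. The points are the edges of $K_n$ and the triples are its triangles, so $M=n(n-1)/6$ and $D=n-2$. The designs are the Steiner triple systems. Keevash \cite{Kee} proved that their number is $(n/e^2+o(n))^{n^2/6}$. Hence $\D(P)=o(n^2)$, and also $\beta M\log D/D=o(n^2)$.
\end{exm}

\subsection{Edge-colourings and Latin squares}

Let $G$ be a simple $d$-regular bipartite graph with $n$ vertices on each side, $d\ge2$. The points are the edges of $G$ and the pairs (vertex, colour), with $d$ colours. To an edge $uv$ and a colour $s$ we associate the triple $\{uv,(u,s),(v,s)\}$. The assumptions of Section \ref{sec:pre} hold with $M=nd$ and $D=d$. The designs are the proper $d$-edge-colourings of $G$. Latin squares are the case $G=K_{n,n}$.

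\begin{prop}\label{pr:col}
This system satisfies $(E_\beta)$ with $\beta=3(1+\log d)^2$.
\end{prop}

\begin{proof}
Give independent uniform labels to the left vertices and to the edges not coloured by $R$. Scan the left vertices by decreasing label. At each of them, reveal the colours of its edges by decreasing label.

Condition on $X$, on the label $t$ of a left vertex $u$ and on the label $t'$ of an edge $uv$. Let $e$ be the triple of $X$ at $uv$. Consider another colour $s$ whose triple at $uv$ has positive $q$-weight. In $X\setminus R$, this colour appears on an edge $uv'$ with $v'\ne v$, and on an edge $u'v$ with $u'\ne u$. It counts in $Z_{uv}$ only if both edges come after $uv$, which has probability $tt'$. The product $tt'$ has density $\log(1/w)$ on $[0,1]$, so Jensen's inequality gives
\[
H(Q)\le\sum_eq_e\Big(\log\frac1{q_e}+\int_0^1\log\big(q_e+(1-q_e)w\big)\log\frac1w\,dw\Big).
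\]
The integral is non-positive. With $z=\max(q_e,1/d)$, it is also at most
\begin{align*}
-2+\int_0^1\log\Big(1+\frac zw\Big)\log\frac1w\,dw
&\le-2+\int_0^z\log\frac{2z}w\log\frac1w\,dw+\int_z^1\frac zw\log\frac1w\,dw\\
&\le-2+z\Big(3+2\log d+\tfrac12\log^2d\Big).\qedhere
\end{align*}
\end{proof}

\begin{exm}[The sequential law]\label{ex:seq}
Choose the colour classes one after the other, each as a uniform perfect matching of the graph that remains. Let $Q_*$ be the resulting law. By the Egorychev--Falikman theorem \cite{Ego,Fal}, a $k$-regular bipartite graph with $n$ vertices on each side has at least $k^nn!/n^n\ge(k/e)^n$ perfect matchings. Therefore
\[
H(P)\ge H(Q_*)\ge n\sum_{k=1}^d\log(k/e)\ge nd(\log d-2),
\]
and $\D(P)=\D(Q_*)=0$.
\end{exm}

Theorem \ref{th:main}, Proposition \ref{pr:col} and Example \ref{ex:seq} give the following statement, which contains \eqref{eq:intro}.

\begin{thm}\label{th:col}
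For all laws $Q,Q'$ on the proper $d$-edge-colourings of $G$,
\[
\tilde W(Q,Q')^2\le C\big(\D(Q)+\D(Q')+n\log^3d\big)\le C\big(\K(Q|P)+\K(Q'|P)+n\log^3d\big).
\]
\end{thm}

\begin{rmk}
For general graphs an additive term cannot be avoided. Take $k=n/d\ge2$ copies of $K_{d,d}$ and delete one edge from each. Restore regularity with $k$ edges that join the copies in a ring. These $k$ edges have the same colour in every colouring. Conditioning on this colour being $1$ or $2$ gives two laws with relative entropy $\log d$ and $\tilde W^2\ge n/d$.
\end{rmk}

\section{Applications to concentration and sampling}\label{sec:app}

\subsection{Exponential inequalities}

Assume $(E_\beta)$ and put $\Delta=2\D(P)+\beta M\log D/D$. Theorem \ref{th:main} implies
\begin{equation}\label{eq:wti}
\tilde W(Q,Q')^2\le C_0\big(\K(Q|P)+\K(Q'|P)+\Delta\big).
\end{equation}
For a non-empty $A\subset\Omega$, Talagrand's convex distance is
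\[
d_T(x,A)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \min_{y\in A}\ \sum_{e\in x}\alpha_e\1_{e\notin y}.
\]

\begin{cor}\label{cor:tal}
For every non-empty $A\subset\Omega$ and every $t>0$,
\[
P(A)\,P\big(d_T(X,A)\ge t\big)\le\exp(\Delta-t^2/C_0).
\]
If $f$ satisfies \eqref{eq:cert} with $\sum_{e\in x}\alpha_e(x)^2\le\sigma^2$ for all $x$, then
\[
P(|f-P[f]|\ge t)\le2\exp\Big(\Delta-\frac{t^2}{C_0\sigma^2}\Big).
\]
\end{cor}

\begin{proof}
We use Marton's argument, discarding the trivial case of empty events. Let $Q$ and $Q'$ be $P$ conditioned on $\{d_T(\cdot,A)\ge t\}$ and on $A$ respectively. For any coupling, the Cauchy--Schwarz inequality gives
\[
t^2\le d_T(X,A)^2\le\sum_{e\in X}\pi(e\notin Y\mid X)^2 .
\]
So $\tilde W(Q,Q')\ge t$, and \eqref{eq:wti} gives the first claim.

For the upper tail, apply \eqref{eq:dual} and \eqref{eq:wti} to $Q=P(\cdot\mid f\ge P[f]+t)$ and $Q'=P$. For the lower tail, take $Q=P$ and $Q'=P(\cdot\mid f\le P[f]-t)$.
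\end{proof}

We call $f$ Lipschitz if $|f(x)-f(y)|\le|x\setminus y|$. Such a function satisfies \eqref{eq:cert} with $\alpha\equiv1$, so one can take $\sigma^2=M$. The distance to a fixed family of designs is an example. So is the largest number of disjoint copies of a fixed configuration.

\begin{cor}\label{cor:latin}
Let $X$ be a uniform Latin square of order $n\ge2$.
\begin{enumerate}
\item Every Lipschitz function satisfies \eqref{eq:intro2}.
\item Let $\varphi_c$ be a map from the symbols to $[0,1]$ for each cell $c$, and let $g$ be convex and $1$-Lipschitz on euclidean $\mathbb R^{n^2}$. Then $f(X)=g((\varphi_c(X_c))_c)$ satisfies
\[
P(|f-P[f]|\ge t)\le2e^{-t^2/C},\qquad t\ge C\sqrt n\,\log^{3/2}n.
\]
\end{enumerate}
For a uniform Steiner triple system of order $n\ge n_0(\delta)$, every Lipschitz function satisfies $P(|f-P[f]|\ge\delta n^2)\le2e^{-\delta^2n^2/C}$.
\end{cor}

\begin{proof}
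For Latin squares $\Delta\le Cn\log^3n$. In the second item, \eqref{eq:cert} holds with $\sigma=1$: take for $\alpha$ the absolute values of the coordinates of a subgradient of $g$. For Steiner triple systems $\Delta=o(n^2)$ by Example \ref{ex:sts}.
\end{proof}

\begin{rmk}
The exponent in \eqref{eq:intro2} is optimal up to the constant. Let $f(x)=\sum_{e\in x}s_e$, where the $s_e$ are independent uniform signs; then $f/2$ is Lipschitz. Let $n\le t\le n^2/8$. For fixed $x$, the binomial lower bound gives $f(x)\ge2t$ with probability at least $e^{-Ct^2/n^2}$. On the other hand $P[f]=n^{-1}\sum_{e\in\mathcal T}s_e$ exceeds $t$ with probability at most $e^{-t^2/(2n)}$. So, for large $n$, some choice of signs satisfies $P(f\ge P[f]+t)\ge\frac12e^{-Ct^2/n^2}$.
\end{rmk}

\subsection{Approximate sampling in Wasserstein distance}

Theorem \ref{th:col} involves $Q$ only through its entropy. Thus every law of small deficit is close to the uniform one, even if it gives very unequal weights to the colourings. This applies in particular to the sequential law.

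\begin{cor}\label{cor:samp}
There is a randomized polynomial time algorithm which, given $G$, outputs a proper $d$-edge-colouring $X$ with the following property: $X$ can be coupled with a uniform colouring $Y$ so that
\[
\E|X\setminus Y|\le Cn\sqrt d\,\log^{3/2}d .
\]
In particular, one can generate in polynomial time a Latin square that differs from a uniform one in $O(n^{3/2}\log^{3/2}n)$ cells on average.
\end{cor}

\begin{proof}
By Example \ref{ex:seq} and Theorem \ref{th:col}, $\tilde W(Q_*,P)^2\le Cn\log^3d$. The Cauchy--Schwarz inequality gives a coupling of $Q_*$ and $P$ with $\E|X\setminus Y|\le\sqrt M\,\tilde W(Q_*,P)$.

By the theorem of Jerrum, Sinclair and Vigoda \cite{JSV}, a perfect matching of a bipartite graph can be sampled within total variation distance $\gamma$ of the uniform law, in time polynomial in $n$ and $\log(1/\gamma)$. We use this algorithm for each colour, with $\gamma=1/(dM)$. The output is within total variation distance $1/M$ of $Q_*$, which adds at most $1$ to the expected distance.
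\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} R. Adamczak and B. Polaczyk. Concentration inequalities for some negatively dependent binary random variables. arXiv:2108.12636.
\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.
\bibitem{CK} B. Cuckler and J. Kahn. Entropy bounds for perfect matchings and Hamiltonian cycles. \emph{Combinatorica} 29, 2009.
\bibitem{Dem} A. Dembo. Information inequalities and concentration of measure. \emph{Ann. Probab.} 25, 1997.
\bibitem{Ego} G. P. Egorychev. The solution of van der Waerden's problem for permanents. \emph{Adv. Math.} 42, 1981.
\bibitem{Fal} D. I. Falikman. Proof of the van der Waerden conjecture on the permanent of a doubly stochastic matrix. \emph{Mat. Zametki} 29, 1981.
\bibitem{FQW} W. Fu, Q. Qin and G. Wang. Spectral gap for the binary fixed-margin swap chain. arXiv:2606.22636.
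\bibitem{JM} M. T. Jacobson and P. Matthews. Generating uniformly distributed random Latin squares. \emph{J. Combin. Des.} 4, 1996.
\bibitem{JSV} M. Jerrum, A. Sinclair and E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{J. ACM} 51, 2004.
\bibitem{Kee} P. Keevash. Counting designs. \emph{J. Eur. Math. Soc.} 20, 2018.
\bibitem{Kwan} M. Kwan. Almost all Steiner triple systems have perfect matchings. \emph{Proc. Lond. Math. Soc.} 121, 2020.
\bibitem{KSS} M. Kwan, A. Sah and M. Sawhney. Large deviations in random Latin squares. \emph{Bull. Lond. Math. Soc.} 54, 2022.
\bibitem{KS} M. Kwan and B. Sudakov. Intercalates and discrepancy in random Latin squares. \emph{Random Structures Algorithms} 52, 2018.
\bibitem{LL1} N. Linial and Z. Luria. An upper bound on the number of Steiner triple systems. \emph{Random Structures Algorithms} 43, 2013.
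\bibitem{LL2} N. Linial and Z. Luria. An upper bound on the number of high-dimensional permutations. \emph{Combinatorica} 34, 2014.
\bibitem{Mar} K. Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem{MW} B. D. McKay and I. M. Wanless. Most Latin squares have many subsquares. \emph{J. Combin. Theory Ser. A} 86, 1999.
\bibitem{Rad} J. Radhakrishnan. An entropy proof of Bregman's theorem. \emph{J. Combin. Theory Ser. A} 77, 1997.
\bibitem{Sam} P.-M. Samson. Concentration of measure inequalities for Markov chains and $\Phi$-mixing processes. \emph{Ann. Probab.} 28, 2000.
\bibitem{Sam2} P.-M. Samson. Transport-entropy inequalities on locally acting groups of permutations. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{Tal} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81, 1995.
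\bibitem{TY} K. Tikhomirov and P. Youssef. Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs. arXiv:2007.02729.
\bibitem{Win} O. Wintenberger. Weak transport inequalities and applications to exponential and oracle inequalities. arXiv:1207.4951.
\end{thebibliography}

\end{document}
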